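\documentclass[a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amssymb,mathrsfs,enumitem}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{prop}[theo]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{nota}[theo]{Notation}
\theoremstyle{remark}
\newtheorem{rema}[theo]{Remark}
\newtheorem{exam}[theo]{Example}
\newtheorem{clai}[theo]{Claim}
\newtheorem*{rema*}{Remark}
\setlist[enumerate]{label=(\thetheo.\arabic*),itemsep=.5ex}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\TT}{\mathbb T}
\newcommand{\ft}{\mathfrak t}
\newcommand{\sO}{\mathscr O}
\newcommand{\sE}{\mathscr E}
\newcommand{\sF}{\mathscr F}
\newcommand{\sG}{\mathscr G}
\newcommand{\sQ}{\mathscr Q}
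\newcommand{\sT}{\mathscr T}
\newcommand{\cY}{\mathcal Y}
\newcommand{\sm}{_{\mathrm{sm}}}
\newcommand{\sg}{_{\mathrm{sg}}}
\newcommand{\cc}{\mathrm c}
\newcommand{\tc}{\tilde{\mathrm c}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\ad}{ad}

\begin{document}

\title[Torus quotients among normal K\"ahler spaces]{Finite quotients of complex tori among K\"ahler spaces with arbitrary normal singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the normal compact K\"ahler spaces of dimension $n\ge2$ whose tangent sheaf is semistable with vanishing discriminant. Nothing is assumed about the singularities or about the first Chern class. After a quasi-\'etale cover, the smooth locus of such a space is a principal $(\C^*)^r$-bundle over a complex torus. In particular, the space is log canonical and its canonical sheaf is torsion.

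The space is a torus quotient if and only if its tangent sheaf is polystable, and also if and only if its non-klt locus has dimension less than $(n-1)/2$. This bound is sharp.
\end{abstract}

\maketitle

\section{Introduction}

By Yau's theorem \cite{Yau78}, a compact K\"ahler manifold $(X,\omega)$ of dimension $n$ with $\cc_1(X)=0$ and $\cc_2(X)\cdot\omega^{n-2}=0$ has a finite \'etale cover which is a complex torus. Bimeromorphic geometry forces one to admit singular spaces. Among these, one wishes to recognize in the same way the \emph{torus quotients}, that is, the quotients of complex tori by finite groups acting freely in codimension one.

For projective varieties this was achieved by Shepherd-Barron and Wilson \cite{SBW94}, Greb, Kebekus and Peternell \cite{GKP16}, and Lu and Taji \cite{LT18}. Graf and Kirschner \cite{GK20} proved that a compact K\"ahler threefold with canonical singularities is a torus quotient exactly when $\cc_1(X)=0$ and $\tc_2(X)\cdot\omega=0$, where $\tc_2$ is the second orbifold Chern class. They conjectured the analogous statement for klt spaces of any dimension. Claudon, Graf and Guenancia proved this conjecture \cite{CGG22,CGG24}, and Guenancia and P\u aun gave another proof \cite{GP26}. In a different direction, the condition $\cc_1(X)=0$ can be traded for semistability of the tangent sheaf, if $\cc_2$ is replaced by the Bogomolov discriminant. This is due to Jahnke and Radloff for projective manifolds \cite{JR13} and to Greb, Kebekus and Peternell for projective klt varieties \cite{GKP21}. For log smooth pairs, where bundles of algebraic tori appear, see \cite{Win04,DLB22,Iwa21,Dru21}.

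All these results take mild singularities as a hypothesis. We show that no such hypothesis is needed, not even that $X$ be $\Q$-Gorenstein. Orbifold Chern classes are not available in this generality. We use instead the number
\[ \delta(X,\omega)=\inf\,\big(2n\,\cc_2(\sE)-(n-1)\,\cc_1(\sE)^2\big)\cdot\omega^{n-2}, \]
where $\sE$ runs through the vector bundles on orbifold modifications of $X$ which extend the tangent bundle of the smooth locus $X\sm$ (Definition~\ref{delta}). It is nonnegative if the tangent sheaf $\sT_X$ is semistable.

\begin{theo}[Spaces with vanishing discriminant]\label{main}
Let $(X,\omega)$ be a normal compact K\"ahler space of dimension $n\ge2$. The following are equivalent:
\begin{enumerate}
\item\label{m1} The sheaf $\sT_X$ is $\omega$-semistable and $\delta(X,\omega)=0$.
\item\label{m2} The sheaf $\sT_X$ is $\omega$-semistable and $\PP(\sT_{X\sm})$ has a flat holomorphic connection.
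\item\label{m3} There is a quasi-\'etale Galois cover $X'\to X$ such that $X'\sm$ is a holomorphic principal $(\C^*)^r$-bundle over a complex torus, for some $r\ge0$.
\end{enumerate}
If these conditions hold, then $X$ is log canonical and $K_X$ is torsion.
\end{theo}

\begin{coro}[Characterization of torus quotients, I]\label{cor I}
For $(X,\omega)$ as above, the following are equivalent:
\begin{enumerate}
\item\label{c1} The sheaf $\sT_X$ is $\omega$-polystable and $\delta(X,\omega)=0$.
\item\label{c2} The sheaf $\sT_X$ is $\omega$-semistable, $\delta(X,\omega)=0$, and $X$ is klt outside an analytic subset of dimension less than $(n-1)/2$.
\item\label{c3} The space $X$ is a torus quotient.
\end{enumerate}
\end{coro}

The last condition in \ref{c2} is automatic for isolated singularities, and hence for surfaces. In terms of orbifold Chern classes, we obtain the following.

\begin{coro}[Characterization of torus quotients, II]\label{cor II}
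Let $(X,\omega)$ be a normal compact K\"ahler space of dimension $n\ge2$ with quotient singularities in codimension two. Assume one of the following:
\begin{enumerate}
\item\label{d1} $\sT_X$ is $\omega$-semistable and $\big(2n\,\tc_2(X)-(n-1)\,\tc_1(X)^2\big)\cdot\omega^{n-2}=0$.
\item\label{d2} $X$ is log canonical, $\cc_1(X)=0$ and $\tc_2(X)\cdot\omega^{n-2}=0$.
\end{enumerate}
Then \ref{m3} holds. If $n\le4$, or if $X$ is klt, then $X$ is a torus quotient.
\end{coro}

\begin{rema*}
The nontrivial implications in \cite[Theorem~1.1]{GK20} and in the conjecture of Graf and Kirschner are special cases of Corollary~\ref{cor II}, as is the numerical criterion of \cite{GKP21}. We use none of these results. The bounds $(n-1)/2$ and $n\le4$ are optimal (Example~\ref{join}). Neither semistability in \ref{d1} nor log canonicity in \ref{d2} can be omitted (Example~\ref{cone}).
\end{rema*}

\begin{rema*}
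The main point of Theorem~\ref{main} is that log canonicity is a conclusion. Two basic tools of the klt theory are missing here. Differential forms on $X\sm$ may have poles of high order on a resolution, and the decomposition theorem fails already for log canonical varieties \cite{BFPT24}.
\end{rema*}

\subsection*{Further problems}
We do not know whether semistability is needed in \ref{m2}. It would also be desirable to compare $\delta(X,\omega)$ with the Chern numbers of Wahl and Langer \cite{Wah93,Lan00}. We do not do this here.

\subsection*{Outline of proof of Theorem~\ref{main}}
Assume \ref{m1}. We first show that, after a quasi-\'etale cover, $\End\sT_{X\sm}$ extends to a numerically flat bundle on a resolution $Y$. This does not require the infimum defining $\delta$ to be attained. Normalizing the torsion of the resulting projective connection shows that $K_X$ has degree zero, and then that $\Omega^1_{X\sm}$ itself has a numerically flat extension $W$. The flat sections of $W$ are $1$-forms satisfying Maurer--Cartan equations. These equations define a second flat connection. Comparing $W$ with the Deligne extension of that connection, we find that the forms have only logarithmic poles.

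Their residues turn out to be global vector fields. They generate an action of $(\C^*)^r$ along the fibres of the Albanese map, and the moment map shows that $X\sm$ is a principal bundle.

\section{Basic conventions and definitions}

Throughout, $X$ is a connected normal compact complex space of dimension $n\ge2$, and $\omega$ is a K\"ahler metric in the sense of \cite[Section~3]{GK20}. We also write $\omega$ for its class and its pullbacks.

An open subset of $X$ is \emph{big} if its complement is analytic of codimension at least two. A \emph{quasi-\'etale cover} is a finite surjective map from a connected normal space which is \'etale over a big open set. These covers correspond to the subgroups of finite index in $\pi_1(X\sm)$. The class $\omega$ pulls back to a K\"ahler class on each of them \cite[Section~3]{GK20}. A statement about a modification of $X$ holds \emph{in codimension two over $X$} if it holds over the complement of an analytic subset of $X$ of codimension at least three.

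\begin{nota}[Resolutions]\label{res}
We denote by $\pi\colon Y\to X$ the functorial resolution \cite[3.36, 3.45]{Kol07}. The set $E=\bigcup E_j=\pi^{-1}(X\sg)$ is a simple normal crossing divisor, and we identify $Y\setminus E$ with $X\sm$. There is a divisor $H=\sum h_jE_j$ with all $h_j>0$ such that $-H$ is $\pi$-ample. Local vector fields on $X$ lift to sections of $\sT_Y(-\log E)$ \cite[Section~4]{GKK10}. When $X$ is replaced by a cover, $Y$ changes accordingly.
\end{nota}

If a vector bundle on a modification of $X$ has a section over a big open subset of $X$, then that section is meromorphic. Indeed, it extends to the reflexive hull of the direct image.

\begin{defi}[Stability]
The \emph{degree} of a torsion-free sheaf $\sF$ on $X$ is $\cc_1(\pi^*\sF/\mathrm{tors})\cdot\omega^{n-1}$. Stability always refers to this degree.
\end{defi}

The degree depends only on the restriction to a big open set. Semistability and polystability are preserved by reflexive pullback to quasi-\'etale Galois covers.

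\begin{defi}[Numerical flatness]
A vector bundle on a compact K\"ahler manifold is \emph{numerically flat} if it is an iterated extension of unitary flat bundles. It is \emph{unipotent} if it is an iterated extension of trivial line bundles.
\end{defi}

\begin{theo}[Simpson {\cite[Section~3]{Sim92}}, see also \cite{Den21}]\label{simpson}
Every numerically flat bundle carries a canonical flat holomorphic connection $\nabla$. These connections are compatible with tensor operations and pullbacks, and all global holomorphic sections are parallel.
\end{theo}

The fundamental group is a bimeromorphic invariant of compact manifolds. Hence the property of a bundle on $X\sm$ to have a numerically flat extension to $Y$ persists on quasi-\'etale covers.

\begin{theo}[Campana {\cite[Section~2 and Theorem~7.8]{Cam04}}, see also \cite{CCE15}]\label{campana}
Let $Y$ be a compact K\"ahler manifold such that no invertible subsheaf of any $\Omega^p_Y$ has positive Kodaira--Iitaka dimension. Then $Y$ is special, and every complex linear representation of $\pi_1(Y)$ has virtually abelian image.
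\end{theo}

\section{Flat bundles near the exceptional divisor}

This section collects consequences of the negativity of $E$. The arguments are of a classical kind, but we need them with flat coefficients and for arbitrary normal singularities.

\subsection{Monodromy and residues}

\begin{lemm}[Negativity]\label{neg}
There is a K\"ahler class $\beta$ on $Y$ for which the matrix $(E_j\cdot E_k\cdot\beta^{n-2})$ is negative definite. Moreover, let $x_j\ge0$ be real numbers, and suppose that for each $j$ there is a relation
\[ x_j^2\,[E_j]|_{E_j}+\sum_{k\ne j}\ \sum_{C\subset E_j\cap E_k}y_{j,C}\,[C]=0\quad\text{in }H^2(E_j,\C),\qquad |y_{j,C}|\le x_jx_k, \]
where $C$ runs through the connected components. Then all $x_j$ vanish.
\end{lemm}

\begin{proof}
Take $\beta=\omega-\varepsilon H$ with $\varepsilon>0$ small, and put $d=\dim\pi(E_j)\le n-2$. The term of lowest order in $\varepsilon$ of $H\cdot E_j\cdot\beta^{n-2}$ is a positive multiple of $-\omega^d\cdot(-H)^{n-1-d}\cdot E_j<0$. So our symmetric matrix has nonnegative entries off the diagonal, and it maps the positive vector $(h_j)$ to a negative vector. It is therefore negative definite. Multiplying the relations by $\beta^{n-2}$ and summing gives $(\sum x_jE_j)^2\cdot\beta^{n-2}\ge0$, which proves the second assertion.
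\end{proof}

\begin{prop}[Local monodromy and residues]\label{mono}\leavevmode
\begin{enumerate}
\item\label{qu} Every complex local system on $X\sm$ has quasi-unipotent monodromy around each $E_j$.
\item\label{nores} If $L$ is a unitary flat line bundle on $Y$, then every global section of $\Omega^1_Y(\log E)\otimes L$ lies in $\Omega^1_Y\otimes L$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $N_j$ be a small tubular neighbourhood of $E_j$. The loop around $E_j$ is central in $\pi_1(N_j\setminus E)$. So the local system splits on $N_j\setminus E$ into generalized eigenspaces $\mathbb V_s$, $s\in\C^*$. Let $\lambda\colon\C^*\to\R$ be any homomorphism of abstract groups, and consider
\[ \psi_j=\sum_s\lambda(s)\cdot(\lambda\circ\det\mathbb V_s)\in H^1(N_j\setminus E,\R). \]
Its value on the loop around $E_j$ is $x_j^2:=\sum_s\operatorname{rk}(\mathbb V_s)\lambda(s)^2$. Its value on a loop around $E_k$ near $C\subset E_j\cap E_k$ is $y_{j,C}=\sum\lambda(s)\lambda(s')$, summed over the joint eigenvalues of the two commuting monodromies. By Cauchy--Schwarz, $|y_{j,C}|\le x_jx_k$. The Gysin sequence gives the relation of Lemma~\ref{neg}. Hence every $\lambda$ kills all eigenvalues, and so they are roots of unity.

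Now let $\varphi$ be a section as in \ref{nores}. Its residues $\rho_j\in H^0(E_j,L)$ are parallel, so they extend to flat sections on $N_j$. The scalar logarithmic form $\langle\varphi,\rho_j\rangle$ on $N_j$ has the locally constant residues $\langle\rho_k,\rho_j\rangle$. The residue sequence gives the relation of Lemma~\ref{neg} with $x_j=|\rho_j|$. So all $\rho_j$ vanish.
\end{proof}

\subsection{Extension results}

The use of Bogomolov--Sommese vanishing in the next lemma follows the proofs of extension theorems for differential forms; compare \cite{Fle88,GKK10}.

\begin{lemm}[Poles]\label{poles}
Let $M$ be a numerically flat bundle on $Y$.
\begin{enumerate}
\item\label{sections} Every section of $M$ over $X\sm$ extends to $Y$. In particular it is parallel, and it vanishes nowhere unless it is zero.
\item\label{logpoles} Suppose that $M$ is an iterated extension of unitary flat line bundles. Let $\theta$ be an $M$-valued holomorphic $1$-form on $X\sm$ such that $\nabla\theta$ lies in $\Omega^2_Y(\log E)\otimes M$ in codimension two over $X$. Then $\theta$ is a section of $\Omega^1_Y(\log E)\otimes M$ on all of $Y$.
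\end{enumerate}
\end{lemm}

\begin{proof}
Let $B=\sum b_jE_j\ge0$ be the polar divisor of the given meromorphic section of $M$, respectively of $\Omega^1_Y(\log E)\otimes M$. Suppose that $B\ne0$, and let $c=b_1/h_1$ be the largest of the ratios $b_j/h_j$. Let $F$ be a component of a general fibre of $E_1\to\pi(E_1)$. It is a projective manifold of positive dimension, and
\[ -B|_F=-cH|_F+(cH-B)|_F \]
is ample plus effective, hence big. It follows that $H^0(F,M(B)|_F)=0$. In case \ref{sections}, the leading coefficient along $E_1$ is a nonzero element of this group, a contradiction.

In case \ref{logpoles}, the leading coefficient $\psi$ restricts to a nonzero section of $(\Omega^1_Y(\log E)\otimes M(B))|_F$. The bundle $\Omega^1_Y(\log E)|_F$ has a filtration whose quotients are trivial or equal to $\Omega^1_F(\log(E-E_1)|_F)$. If $\dim F\ge2$, no big line bundle maps nontrivially to any of these, by Bogomolov--Sommese vanishing \cite[Corollary~6.9]{EV92}. So $\dim F=1$. Then $\pi(E_1)$ has codimension two, and $\nabla\theta$ is logarithmic at a general point of $E_1$.

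Near such a point choose a flat frame of $M$ and coordinates with $E_1=\{z=0\}$. Put $v=z\,\partial/\partial z$, and count pole orders of forms with respect to $\Omega^1_Y(\log E)$. The residue of $\psi$ is a section of $M(B)|_{E_1}$, hence zero. So $\iota_v\theta$ has a pole of order less than $b_1$. The same is then true of the Lie derivative $\mathcal L_v\theta=\iota_v\,d\theta+d\,\iota_v\theta$. But the coefficient of $z^{-b_1}$ in $\mathcal L_v\theta$ is $-b_1\psi\ne0$. This is a contradiction.
\end{proof}

\begin{lemm}[Extension of cohomology classes]\label{ext}
Let $M$ be numerically flat on $Y$, and let $Z\subset X$ be analytic of codimension at least three. Then $H^1(Y,M)\to H^1(Y\setminus\pi^{-1}(Z),M)$ is bijective.
\end{lemm}

\begin{proof}
We have $R^i\pi_*(K_Y\otimes M^*)=0$ for $i>0$, by applying \cite{Tak85} to the unitary pieces. Put $\sG=\pi_*(K_Y\otimes M^*)$ and embed $X$ locally in $\C^N$. Relative duality \cite{RRV71} gives
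\[ R\pi_*M\cong R\mathscr Hom_{\sO_{\C^N}}(\sG,\sO_{\C^N})[N-n]. \]
Locally, this is a complex of free $\sO_{\C^N}$-modules in degrees $\ge n-N$. By Scheja's theorem, $\mathscr H^i_Z(\sO_{\C^N})=0$ for $i<N-\dim Z$. Hence $H^i_{\pi^{-1}(Z)}(Y,M)=0$ for $i<n-\dim Z$, and in particular for $i\le2$.
\end{proof}

\begin{lemm}[Connections and degree]\label{degree}
If $K_{X\sm}$ has a holomorphic connection, then $K_X$ has degree zero.
\end{lemm}

\begin{proof}
The differences of local potentials of $\omega$ are real parts of holomorphic functions. Their differentials define a class in $H^1(X,\Omega_X^1)$ which, suitably normalized, pulls back to the Dolbeault class of $\omega$ on $Y$. Since $\dim X\sg\le n-2$, the set $X\sg$ has an $(n-1)$-complete neighbourhood \cite{Dem90}. On it, coherent cohomology vanishes in degree $n-1$ \cite{AG62}. So $\omega^{n-1}$ is $\bar\partial$-exact near $E$, and its Dolbeault class on $Y$ has a representative with compact support in $X\sm$. On the other hand, the connection makes the Chern form of $K_Y$ a $\bar\partial$-exact form on $X\sm$. Stokes' theorem gives $K_Y\cdot\omega^{n-1}=0$.
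\end{proof}

\section{Chern classes on singular spaces}

\begin{defi}[Models]
Let $\sF$ be a reflexive sheaf of rank $s$ on $X$, locally free on a big open set $V\subset X\sm$. A \emph{model of $\sF$ over $V$} consists of a compact K\"ahler orbifold $\cY$, a bimeromorphic morphism $\cY\to X$ which is an isomorphism of orbifolds over $V$, and an orbifold vector bundle $\sE$ on $\cY$ extending $\sF|_V$. We allow isotropy along exceptional divisors. Put
\[ \Delta(\sE)=\big(2s\,\cc_2(\sE)-(s-1)\,\cc_1(\sE)^2\big)\cdot\omega^{n-2},\qquad
e(\sE)=\big(2\,\cc_2(\sE)-\cc_1(\sE)^2\big)\cdot\omega^{n-2}. \]
\end{defi}

\begin{defi}[Discriminant]\label{delta}
We define $\delta(X,\omega)\in\R\cup\{-\infty\}$ as the infimum of $\Delta(\sE)$ over all models of $\sT_X$ over $X\sm$.
\end{defi}

The idea of minimizing over extensions is taken from Chen \cite{Che22}, who works with smooth resolutions.

\begin{rema}[Comparison with orbifold Chern classes]\label{compare}
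Suppose that $X$ has quotient singularities in codimension two. Then $\tc_2(X)$ and $\tc_1(X)^2$ are defined as in \cite[Section~5]{GK20}: one represents $\omega^{n-2}$ by a class with compact support in the orbifold locus and integrates there. By Koll\'ar and Ou \cite[Theorem~1]{KO25}, there is a projective modification $\cY\to X$ with quotient singularities which is an isomorphism over $X\sm$ and in codimension two over $X$. It is a K\"ahler orbifold \cite{Wu23}, and its tangent bundle is a model of $\sT_X$. Hence
\[ \delta(X,\omega)\le\big(2n\,\tc_2(X)-(n-1)\,\tc_1(X)^2\big)\cdot\omega^{n-2}. \]
\end{rema}

\begin{defi}[Almost flat sheaves]
A reflexive sheaf on $X$ is \emph{almost flat} if it is semistable of degree zero and has a sequence of models $\sE_k$, over a fixed big open set, with $e(\sE_k)\to0$.
\end{defi}

The two results of this section are the following.

\begin{prop}[Structure of almost flat sheaves]\label{flat}
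Let $\sF$ be almost flat. The reflexive hulls of its Jordan--H\"older factors are unitary flat on $X\sm$. After a quasi-\'etale Galois cover, $\sF|_{X\sm}$ extends to a numerically flat bundle on $Y$.
\end{prop}

\begin{prop}[Flat connections on the smooth locus]\label{conn}\leavevmode
\begin{enumerate}
\item\label{conn1} A semistable reflexive sheaf which is a flat bundle on $X\sm$ is almost flat.
\item\label{conn2} Let $M$ be numerically flat on $Y$. Every flat holomorphic connection on $M|_{X\sm}$ has logarithmic poles, as a connection on $M$, in codimension two over $X$.
\end{enumerate}
\end{prop}

\subsection{Auxiliary results}\label{aux}

We use the following known facts; see \cite{Ou25,IJZ25} for the orbifold setting.
\begin{itemize}
\item Finitely many models over $V$ can be pulled back to a common orbifold, which may be taken to dominate $Y$. A subbundle over $V$ extends to a subbundle on a higher model. Both statements follow from functorial resolution in orbifold charts.
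\item Let $\sE$ be a model of a stable sheaf and $\eta$ a K\"ahler form on $\cY$. For small $t>0$, the bundle $\sE$ is stable with respect to $\omega+t\eta$. It then has a Hermite--Einstein metric \cite{Fau22}.
\item Consequently, reflexive tensor products of semistable sheaves are semistable, and $\Delta(\sE)\ge0$ for every model of a semistable sheaf.
\end{itemize}

Let $\sE$ and $\sE'$ be models of semistable sheaves of degree zero, of ranks $s$ and $s'$. The last fact and the Hodge index theorem give $0\le-\cc_1(\sE)^2\cdot\omega^{n-2}\le s\,e(\sE)$, and then
\[ e(\sE\otimes\sE')=s'e(\sE)+s\,e(\sE')-2\,\cc_1(\sE)\cdot\cc_1(\sE')\cdot\omega^{n-2}\le2\big(s'e(\sE)+s\,e(\sE')\big). \]
Moreover, $e$ is additive in exact sequences. So almost flatness passes to duals, to tensor products, and to subsheaves and torsion-free quotients of degree zero, with reflexive hulls understood. It also passes to quasi-\'etale covers: normalize the models in the cover and resolve.

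The next lemma allows us to work with an infimum that may not be attained.

\begin{lemm}[Sections of models with small $e$]\label{small}
For each big open set $V\subset X\sm$ there is an $\varepsilon>0$ with the following property. Let $(\cY,\sE)$ be a model over $V$ of a semistable sheaf of degree zero, with $\cY$ dominating $Y$, and let $\sigma\in H^0(V,\sE)$. If $e(\sE)<\varepsilon$, then $\sigma$ is a section of $\sE\otimes K_{\cY/Y}$ in codimension two over $X$. If $e(\sE)=0$, then $\sigma$ is a section of $\sE$ in codimension two over $X$.
\end{lemm}

\begin{proof}
Assume $\sigma\ne0$. After blowing up, $\sigma$ generates a line subbundle $\sO_\cY(-B)\subset\sE$, where $B$ is a divisor supported over $X\setminus V$. The quotient is semistable of degree zero, so $-B^2\cdot\omega^{n-2}\le e(\sE)$. We have to show that $B\le K_{\cY/Y}$, respectively $B=0$, in codimension two over $X$.

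Pull $B$ back, as a $\Q$-divisor, to a resolution $\tilde Y$ of the underlying space of $\cY$. Let $S$ be one of the finitely many components of $X\setminus V$ of codimension two. A transversal slice at a general point of $S$ is a surface germ. Its preimages form a morphism $p\colon\tilde Y_S\to Y_S$ of smooth surfaces, which is a sequence of point blow-ups. Let $F_i$ be the total transforms of their exceptional curves, and let $B_S$ be the restriction of $B$. Then
\[ K_{\tilde Y_S/Y_S}=\sum F_i,\qquad B_S=p^*B_0+\sum m_iF_i,\qquad -B_S^2=-B_0^2+\sum m_i^2, \]
where $B_0$ is supported on $E\cap Y_S$. The intersection form of $E\cap Y_S$ is negative definite and does not depend on the model. By the projection formula,
\[ B^2\cdot\omega^{n-2}=\sum_S B_S^2\cdot\int_S\omega^{n-2}. \]
So all $B_S$ vanish if $e(\sE)=0$.

For $\varepsilon$ small, $e(\sE)<\varepsilon$ forces all $m_i$ and all coefficients of $B_0$ to be less than $1/2$. Consider a prime divisor on $\tilde Y_S$ with coefficient $k$ in $\sum F_i$. As $E\cap Y_S$ has normal crossings, its coefficient in $2p^*B_0$ is less than $k+1$. Hence its coefficient in $B_S$ is less than $k+1$. Suppose that it comes from a divisor on $\cY$ with isotropy of order $m$. In an orbifold chart, $B$ then has an integral coefficient less than $m(k+1)$, while $K_{\cY/Y}$ has coefficient $m(k+1)-1$.
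\end{proof}

\subsection{Proof of Proposition~\ref{flat}}

The first two steps adapt the limiting argument of \cite{Che22} to varying orbifolds. For klt spaces, see also \cite{FO25,GP26}.

\subsubsection*{Step 1: A flat limit}
Let $\sQ$ be the reflexive hull of a Jordan--H\"older factor. It is stable and almost flat, with models $(\cY_k,\sQ_k)$ over some $V$. Choose K\"ahler forms $\omega_k=\omega+t_k\eta_k$ on $\cY_k$. For $t_k$ small enough, $\sQ_k$ has an $\omega_k$-Hermite--Einstein metric $h_k$, the forms $\omega_k$ converge to $\omega$ in $C^\infty_{\mathrm{loc}}(V)$, and
\[ \cc_1(\sQ_k)\cdot\omega_k^{n-1}\to0,\qquad\big(2\,\cc_2(\sQ_k)-\cc_1(\sQ_k)^2\big)\cdot\omega_k^{n-2}\to0. \]
By the Chern--Weil formula, the $L^2$ norm of the curvature of $h_k$ tends to zero. By $\varepsilon$-regularity for Yang--Mills connections, the curvature tends to zero locally uniformly on $V$ \cite{Nak88}. Pass to a subsequence. Uhlenbeck's theorem \cite{Uhl82} gives a unitary flat bundle $U$ on $V$ and isometries $g_k\colon(\sQ,h_k)\to U$, defined over an exhaustion of $V$, under which the Chern connections converge in $C^\infty_{\mathrm{loc}}$ to the flat connection.

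\subsubsection*{Step 2: Identification of the limit}
Each $x\in X$ has a neighbourhood $N$ on which $\omega$ has a bounded potential $\phi$ and $\sQ$ has finitely many generators $\sigma_i$. We may assume that there is a finite map $f$ from $N$ onto a ball in $\C^n$, with $f(x)=0$. The set $S=f(N\setminus V)$ has codimension at least two. Choose a linear disc through $0$ whose boundary misses $S$. The boundaries of all nearby affine discs lie in a compact set disjoint from $S$. Call its preimage $K\subset N\cap V$.

Every point near $0$ and outside $S$ lies on such a disc which misses $S$ altogether, and this is an open condition on the disc. For large $k$, the function $\log|\sigma_i|^2_{h_k}+\phi$ is subharmonic on the preimage of the disc. Hence there is a neighbourhood $N'$ of $x$ such that $|\sigma_i|_{h_k}\le C\sup_K|\sigma_i|_{h_k}$ on each compact subset of $N'\setminus f^{-1}(S)$, for $k$ large. The maximum principle on small discs gives bounds of the same kind near the remaining points of $N'\cap V$.

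Cover $X$ by finitely many sets $N'$, and let $m_k$ be the largest of the corresponding numbers $\sup_K|\sigma_i|_{h_k}$. The maps $g_k/m_k$ are locally bounded on $V$, and they solve $\bar\partial$-equations with convergent coefficients. A subsequence converges to a holomorphic map $g\colon\sQ|_V\to U$. It is nonzero by our normalization.

By Levi's extension theorem, the image of $g$ extends to a torsion-free quotient $\sQ'$ of $\sQ$ on $X$. Give $\det\sQ'$ the singular metric induced from $U$. The logarithms of the norms of its local sections are plurisubharmonic on a big open set, so they extend plurisubharmonically to $X$. Thus the curvature current is seminegative and $\deg\sQ'\le0$, with equality only if this current vanishes on $V$. By stability, $g$ has full rank, and then $\det g$ has no zeros. So $\sQ|_V\cong U$. This isomorphism extends to $X\sm$ by reflexivity, since $\pi_1(V)=\pi_1(X\sm)$.

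\subsubsection*{Step 3: Extension of the factors}
By Selberg's lemma, the monodromy groups of all the factors become torsion-free on a quasi-\'etale Galois cover. Replace $X$ by this cover. The monodromies around the $E_j$ are unitary, and they are quasi-unipotent by \ref{qu}. So they have finite order and are therefore trivial. Hence the factors extend to unitary flat bundles on $Y$.

\subsubsection*{Step 4: Extension of the sheaf}
We use induction on the length of the filtration. On a big open set $V$ we have an exact sequence
\[ 0\to M|_V\to\sF|_V\to U|_V\to0, \]
where $M$ is numerically flat and $U$ is unitary flat on $Y$. It has models $0\to M_k\to\sE_k\to U_k\to0$ on orbifolds $p_k\colon\cY_k\to Y$, with $e(M_k)\to0$ and $e(U_k)\to0$. Put $N=M\otimes U^*$ and $N_k=M_k\otimes U_k^*$. By Section~\ref{aux}, $e(N_k^*\otimes p_k^*N)\to0$.

Fix a large $k$. By Lemma~\ref{small}, the identity over $V$ extends to a morphism $N_k\to p_k^*N\otimes K_{\cY_k/Y}$ over $X\setminus Z$, where $Z$ has codimension at least three. Quotient singularities are rational, so $Rp_{k*}K_{\cY_k/Y}=\sO_Y$. Thus the extension class of $\sE_k$ maps to a class in $H^1(Y\setminus\pi^{-1}(Z),N)$, which restricts to the class of $\sF$ on $V\setminus Z$. By Lemma~\ref{ext}, it is the class of an extension of $U$ by $M$ on $Y$. This extension agrees with $\sF$ on $V\setminus Z$, hence on $X\sm$. \qed

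\subsection{Proof of Proposition~\ref{conn}}

Take a flat bundle on $X\sm$. Let $\cY$ be the K\"ahler orbifold obtained from $Y$ by taking $m$-th roots of all the $E_j$. By \ref{qu}, the local monodromies in its charts are unipotent for suitable $m$. Deligne's canonical extension \cite{Del70} is an orbifold bundle $\sE$ on which the connection has logarithmic poles with nilpotent residues. The Chern character of $\sE$ is computed by traces of products of these commuting residues \cite[Appendix~B]{EV86}. So the real Chern classes of $\sE$ vanish, which proves \ref{conn1}.

In the situation of \ref{conn2}, both $M^*\otimes\sE$ and $\sE^*\otimes M$ are models of semistable sheaves of degree zero, with $e=0$. Apply Lemma~\ref{small} to the identity in each of them. It shows that $M=\sE$ on $\cY$ in codimension two over $X$. So the connection is logarithmic there. The same then holds on $Y$, because the logarithmic cotangent bundle of $Y$ pulls back to that of $\cY$. \qed

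\section{The poles of the flat forms}

This section reduces Theorem~\ref{main} to a log canonical situation.

\begin{theo}\label{reduction}
Assume that $\sT_X$ is semistable and that $\End\sT_X$ is almost flat. After a quasi-\'etale Galois cover, there are a unipotent bundle $W$ on $Y$ and a morphism $\theta\colon W\to\Omega^1_Y(\log E)$ which is an isomorphism over $X\sm$.
\end{theo}

\begin{proof}
We replace $X$ by quasi-\'etale covers several times. The properties obtained persist on further covers, so the composite can be made Galois at the end of Step~2. Write $\sT=\sT_{X\sm}$.

\emph{Step 1: The tangent bundle is flat.}
By Proposition~\ref{flat}, we may assume that $\End\sT$ extends to a numerically flat bundle on $Y$. Its multiplication is parallel by \ref{sections}. So the canonical connection comes from a flat connection on $\PP(\sT)$.

Two local lifts of this connection to $\sT$ differ by $\alpha\otimes\mathrm{id}$ for a $1$-form $\alpha$. Their torsions differ by $(u,v)\mapsto\alpha(u)v-\alpha(v)u$, whose trace in $v$ is $(n-1)\alpha(u)$. As $n\ge2$, there is a unique lift with trace-free torsion; this is the usual normalization in the theory of $G$-structures. The normalized lifts glue to a holomorphic connection on $\sT$. By Lemma~\ref{degree}, $\deg\sT_X=0$.

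Let $\kappa$ be the curvature of the induced connection on $\det\sT$. It is a holomorphic $2$-form. If $\kappa=0$, then $\det\sT$ is flat. Otherwise, tensoring with $\kappa$ embeds $\sT\otimes\sT$ in $\End\sT\otimes\End\sT$ as a subsheaf of degree zero. Then $\sT\otimes\sT$ is almost flat, and its determinant $(\det\sT)^{2n}$ is flat by Proposition~\ref{flat}. In both cases $\det\sT$ has a flat connection. Together with the flat connection on $\PP(\sT)$, it defines a flat connection on $\sT$.

By \ref{conn1} and Proposition~\ref{flat}, we may now assume that there are a numerically flat bundle $W$ on $Y$ and an isomorphism $\theta\colon W|_{X\sm}\to\Omega^1_{X\sm}$.

\emph{Step 2: The factors are line bundles.}
By \ref{sections}, linearly independent sections of $\mathrm{Sym}^m\Omega^p_Y$ are independent at each point of $X\sm$. So no invertible subsheaf of $\Omega^p_Y$ has positive Kodaira--Iitaka dimension. The same holds on every further cover, and Theorem~\ref{campana} applies. After a cover, the closure of the monodromy group of the sum of the unitary factors of $W$ is therefore a connected compact abelian group. Then $W$ is an iterated extension of unitary flat line bundles $L_i$. Each $L_i$ and each $L_i\otimes L_j^{-1}$ is trivial or has infinite order.

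\emph{Step 3: The poles are logarithmic.}
View $\theta$ as a $W^*$-valued $1$-form on $X\sm$. Then $\nabla\theta$ is a section of $\Omega^2_{X\sm}\otimes W^*\cong\bigwedge^2W\otimes W^*$, and it is parallel by \ref{sections}. In other words, there is a parallel skew-symmetric bracket on $W^*$ with
\[ \nabla\theta+\tfrac12[\theta,\theta]=0. \]
Differentiating gives the Jacobi identity, because $\theta$ is an isomorphism at each point. Hence $\nabla+\ad\theta$ is a flat connection on $W^*|_{X\sm}$. By \ref{conn2}, $\ad\theta$ is logarithmic in codimension two over $X$.

The centre of $W^*$ is a flat subbundle on $Y$, and $\ad$ embeds the quotient by it as a subbundle of $\End W^*$. So $\theta$ is logarithmic modulo the centre, in codimension two over $X$. The form $[\theta,\theta]$ depends only on $\theta$ modulo the centre. Therefore $\nabla\theta$ is logarithmic in codimension two over $X$. By \ref{logpoles}, $\theta$ extends to a morphism $W\to\Omega^1_Y(\log E)$.

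\emph{Step 4: The factors are trivial.}
Let $\chi$ be a unitary character of $\pi_1(Y)$ of infinite order. A nonzero class in $H^1(Y,\C_\chi)$ would define an affine action of $\pi_1(Y)$ on $\C$ with linear part $\chi$ and no fixed point. By Theorem~\ref{campana}, the image has an abelian normal subgroup of finite index. This subgroup contains an element which is not a translation, so it has exactly one fixed point. That point is fixed by the whole group, a contradiction. Thus $H^1(Y,\C_\chi)=0$. By the Hodge decomposition, the associated line bundle $L$ satisfies
\[ H^1(Y,L)=H^0(Y,\Omega^1_Y\otimes L)=0. \]
So there are no nontrivial extensions between nonisomorphic $L_i$, and each $L_i$ embeds in $W$. Restricting $\theta$ gives a nonzero section of $\Omega^1_Y(\log E)\otimes L_i^{-1}$, which is holomorphic by \ref{nores}. Hence $L_i$ does not have infinite order, and so it is trivial.
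\end{proof}

\section{The unipotent case}

\begin{theo}\label{unipotent}
Let $W$ be a unipotent bundle on $Y$, and let $\theta\colon W\to\Omega^1_Y(\log E)$ be a morphism which is an isomorphism over $X\sm$. Then $K_X$ is trivial, $X$ is log canonical, and its non-klt locus is $X\sg$. Moreover, the Albanese map $a\colon Y\to A$ makes $X\sm$ a principal $(\C^*)^r$-bundle over $A$, where $r=n-\dim A$.
\end{theo}

The proof occupies the rest of this section. By Theorem~\ref{simpson}, morphisms of unipotent bundles have constant rank, and their kernels and cokernels are unipotent.

\subsection{The singular locus}

The determinant of $\theta$ is a logarithmic $n$-form on $Y$ without zeros on $X\sm$. So $K_X$ is trivial and $X$ is log canonical. Call $E_j$ \emph{crepant} if this form has a pole along $E_j$. Equivalently, $\theta$ is an isomorphism at the general point of $E_j$.

\begin{clai}\label{crepant}
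Every point of $X\sg$ lies in the image of a crepant component.
\end{clai}

\begin{proof}
Outside these images $X$ is klt, hence has rational singularities. So $W$ is trivial over a small Stein neighbourhood of such a point. A frame of $W^*$ gives vector fields on that neighbourhood, which lift to logarithmic vector fields on $Y$. They are dual to the logarithmic forms given by $\theta$. Hence $\theta$ is an isomorphism there, and any component of $E$ over the neighbourhood would be crepant. So there is none, and the point is smooth.
\end{proof}

This is the familiar argument for the Lipman--Zariski conjecture on klt spaces \cite{GKKP11}. It shows that $X\sg$ is the non-klt locus.

\subsection{Vector fields from residues}

The divisor $K_Y+E$ is linearly equivalent to an effective exceptional divisor, so $\kappa(Y,K_Y+E)=0$. For a log canonical pair of Kodaira dimension zero on a compact K\"ahler manifold, the Albanese map is surjective with connected fibres \cite[Theorem~C]{Wan21}. This applies to $a$.

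By \ref{sections}, the holomorphic $1$-forms on $Y$ span a trivial subbundle $a^*\Omega^1_A\subset W$. So $a$ is a submersion on $X\sm$. Call $E_j$ \emph{horizontal} if $a(E_j)=A$, and \emph{vertical} otherwise. Every crepant component is horizontal, since the holomorphic $1$-forms restrict to generically independent forms on it.

\begin{clai}\label{vertical}
Let $C$ be a complex linear combination of vertical components. If $[C]\in a^*H^2(A,\C)$, then $C=0$.
\end{clai}

\begin{proof}
The condition is defined over $\Q$, so we may take $C$ integral. The map $a^*$ is an injective morphism of Hodge structures, and $\mathrm{Pic}^0(Y)=a^*\mathrm{Pic}^0(A)$. After multiplying $C$ by an integer, we thus have $\sO_Y(C)\cong a^*L$ for a line bundle $L$ on $A$. The meromorphic section with divisor $C$ is holomorphic on general fibres, so it descends to $A$. Hence $C=a^*D_+-a^*D_-$, where $D_\pm$ are effective divisors without common components.

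On $X\sm$ the map $a$ is a submersion and $C$ vanishes. So both $a^*D_+$ and $a^*D_-$ are exceptional. They are also nef, because $A$ is a torus. By Lemma~\ref{neg} they are zero.
\end{proof}

Let $\ft\subset H^0(Y,W^*)=H^0(X,\sT_X)$ be the space of vector fields which annihilate $a^*\Omega^1_A$.

\begin{clai}\label{fields}
The annihilator $W_0\subset W$ of the subbundle $\ft\otimes\sO_Y\subset W^*$ equals $a^*\Omega^1_A$. In particular $\dim\ft=r$, and $\ft$ trivializes $\ker(da)$ on $X\sm$.
\end{clai}

\begin{proof}
Let $E_j$ be horizontal. Then $H^1(Y,\sO_Y)=H^1(A,\sO_A)$ injects into $H^1(E_j,\sO_{E_j})$. By induction on the rank and the five lemma, restriction to $E_j$ is bijective on $H^0$ and injective on $H^1$ for every unipotent bundle. So the residue of $\theta$ along $E_j$, which lies in $H^0(E_j,W^*)$, extends to a global section of $W^*$. Its pairing with a holomorphic $1$-form is a constant that vanishes on $E_j$. Hence it belongs to $\ft$. It follows that the forms in $\theta(W_0)$ have no poles along horizontal components.

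Suppose that $W_0\ne a^*\Omega^1_A$. The quotient is unipotent, so there is a subbundle $W_1\subset W_0$ with an exact sequence
\[ 0\to a^*\Omega^1_A\to W_1\to\sO_Y\to0. \]
Let $u\in H^1(Y,a^*\Omega^1_A)=H^1(A,\Omega^1_A)$ be its class. The map $\theta$ sends this sequence to the residue sequence
\[ 0\to\Omega^1_Y\to\Omega^1_Y(\log E)\to\textstyle\bigoplus_j\sO_{E_j}\to0. \]
The section $1$ of $\sO_Y$ goes to constants $c_j$, which vanish for horizontal $E_j$. Up to a nonzero normalizing factor, we obtain $a^*u=\sum c_j[E_j]$. By Claim~\ref{vertical} all $c_j$ vanish, and hence $u=0$. So the first sequence splits. This yields a holomorphic $1$-form on $Y$ which does not come from $A$, and that is impossible.
\end{proof}

\subsection{The torus action}

By Fujiki and Lieberman \cite{Fuj78,Lie78}, the identity component of the kernel of $\Aut^0(Y)\to A$ is a linear algebraic group acting meromorphically on $Y$. Let $\TT$ be the identity component of its subgroup preserving $E$. Its Lie algebra is $\ft$, and it acts on $X$.

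\begin{clai}
We have $\TT\cong(\C^*)^r$.
\end{clai}

\begin{proof}
Otherwise $\TT$ contains the additive group. A general orbit of that group extends to a map $f\colon\PP^1\to Y$ with $f(\C)\subset X\sm$. The bundle $f^*W$ is trivial. So the map $f^*W\to\Omega^1_{\PP^1}(\log\infty)=\sO_{\PP^1}(-1)$ induced by $\theta$ is zero. As $\theta$ is surjective on $X\sm$, the map $f$ is constant, a contradiction.
\end{proof}

Let $K\subset\TT$ be the maximal compact subgroup, and let $\bar\omega$ be the $K$-average of $\pi^*\omega$. This form is semipositive on $Y$, K\"ahler on $X\sm$, and zero in directions tangent to the fibres of $\pi$. Let $\eta$ be a $K$-invariant K\"ahler form on $Y$. Since $\ft$ annihilates all holomorphic $1$-forms, the action of $K$ is Hamiltonian for every invariant K\"ahler form. By linearity it is Hamiltonian for $\bar\omega$ too. Let $\mu,\nu\colon Y\to\R^r$ be moment maps for $\bar\omega$ and $\eta$. The map $\mu$ is constant on the fibres of $\pi$, so it descends continuously to $X$.

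On $X\sm$ the action of $\TT$ is locally free, so $\mu$ is a submersion along each orbit. Thus $P=\mu(X\sm)$ is open in $\R^r$, and $(\mu,a)\colon X\sm\to P\times A$ is a submersion.

\begin{clai}\label{proper}
The map $(\mu,a)\colon X\sm\to P\times A$ is proper.
\end{clai}

\begin{proof}
It suffices to show that $\mu(X\sg)$ is disjoint from $P$. By Claim~\ref{crepant}, we need only consider $\mu(E_j)$ for $E_j$ crepant. The general fibre of $E_j\to A$ has dimension $r-1$, so the general point of $E_j$ has a stabilizer of positive dimension. There are only countably many subtori. Hence some $\C^*\subset\TT$ fixes $E_j$ pointwise.

The normal bundle of $E_j$ has rank one. So the corresponding component of the moment map $\mu+\varepsilon\nu$ of $\bar\omega+\varepsilon\eta$ has a local extremum along $E_j$. A local extremum of a Hamiltonian generating a circle action on a compact connected symplectic manifold is global \cite{Ati82}. Letting $\varepsilon\to0$, we see that $\mu(E_j)$ lies in a supporting hyperplane of $\mu(Y)$. So it misses the open set $P$.
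\end{proof}

Lift local vector fields from $A$ to smooth vector fields on $X\sm$ which preserve $\mu$. By Claim~\ref{proper}, their flows trivialize $a\colon X\sm\to A$ locally. The general fibre is connected, hence so is every fibre. The orbits of $\TT$ are open in the fibres, so each fibre is a single orbit.

The stabilizer of a point of $X\sm$ is algebraic of dimension zero, hence finite. It acts trivially on $\ft$ and on the tangent space of $A$. Being finite, it then acts trivially on the whole tangent space, and so it is trivial. Since $a$ has local sections, $X\sm\to A$ is a principal $\TT$-bundle. This proves Theorem~\ref{unipotent}. \qed

\section{Proof of main results}

\subsection{Proof of Theorem~\ref{main}}

Under \ref{m1}, the sheaf $\End\sT_X$ is almost flat, because $e(\End\sE)=2\Delta(\sE)$. Under \ref{m2}, it is almost flat by \ref{conn1}. In both cases Theorems~\ref{reduction} and~\ref{unipotent} give a cover $X'$ as in \ref{m3}, which is log canonical with trivial canonical sheaf. Taking norms shows that $K_X$ is torsion, and then $X$ is log canonical \cite[Proposition~5.20]{KM98}.

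Conversely, assume \ref{m3}. Let $G$ be the Galois group, $Y'$ the functorial resolution of $X'$, and $a\colon X'\sm\to A$ the bundle map. The $1$-forms pulled back from $A$ are closed. By \ref{logpoles} and \ref{nores} they are holomorphic on $Y'$, so $a$ extends to $Y'$. The tangent bundle of a principal bundle is the pullback of its Atiyah bundle, which here is an extension of $\sT_A$ by $\sO_A^r$. Thus $\sT_{X'\sm}$ extends to a unipotent bundle $M$ on $Y'$. In particular $\sT_{X'}$ is semistable, and hence so is $\sT_X$.

By \ref{sections}, the action of $G$ extends to $M$. So $M$ defines a model of $\sT_X$ over $X\sm$, on the orbifold $[Y'/G]$, with vanishing Chern classes. This gives $\delta(X,\omega)\le0$, and equality holds by semistability. Finally, the canonical connection of $M$ is $G$-invariant, so $\sT_{X\sm}$ is flat. This proves \ref{m1} and \ref{m2}. \qed

\subsection{Proof of Corollary~\ref{cor I}}

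A torus quotient is klt, and the tangent bundle of its smooth locus is flat with finite monodromy. With Theorem~\ref{main}, this shows that \ref{c3} implies \ref{c1} and \ref{c2}. For the converse implications, replace $X$ by the cover of Theorem~\ref{reduction}. We must show that $r=0$ in Theorem~\ref{unipotent}.

If $\sT_X$ is polystable, then $W$ is trivial on $X\sm$, hence on $Y$ by \ref{sections}. So $Y$ carries $n$ independent logarithmic $1$-forms. They are holomorphic by \ref{nores}, and thus $\dim A=n$.

Now assume \ref{c2} and suppose that $r\ge1$. The non-klt locus $X\sg$ is nonempty; let $d$ be its dimension. The class $\omega^{d+1}\in H^{2d+2}(X,\R)$ vanishes on an open neighbourhood $N$ of $X\sg$. Choose a relatively compact open set $N'\subset X\sm$ with $X=N\cup N'$. The noncompact group $\TT$ acts properly on $X\sm$, so some translate of $N'$ lies in $N$. As $\TT$ is connected, $\omega^{d+1}$ vanishes on $N'$ as well. It follows that $\omega^{2d+2}=0$ on $X$. But $\omega^n\ne0$, so $d\ge(n-1)/2$. This contradicts \ref{c2}. \qed

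\subsection{Proof of Corollary~\ref{cor II}}

We need the following result of Guenancia \cite{Gue16}, which builds on work of Enoki. We recall the argument.

\begin{lemm}\label{semistable}
If $X$ is log canonical and $\cc_1(X)=0$, then $\sT_X$ is semistable.
\end{lemm}

\begin{proof}
Write $K_Y\equiv\sum a_jE_j$ with $a_j\ge-1$. Let $s_j$ be the section defining $E_j$, and let $\Theta_j$ be the Chern form of a smooth metric on $\sO_Y(E_j)$. Choose a volume form $dV$ with $\Ric(dV)=-\sum a_j\Theta_j$. Fix a K\"ahler form $\gamma$ on $Y$ and $0<t<1$. By \cite{Yau78} there are K\"ahler forms $\gamma_\varepsilon\in[\gamma]$ with
\[ \gamma_\varepsilon^n=c_\varepsilon\prod(|s_j|^2+\varepsilon^2)^{a_j+t}\,dV. \]
The densities are bounded in some $L^p$ with $p>1$, so the normalized potentials are bounded uniformly in $\varepsilon$ \cite{Kol98}. Put $f_\varepsilon=\sum\varepsilon^2/(|s_j|^2+\varepsilon^2)$. The Chern--Levine--Nirenberg inequality bounds the integrals of $|\log|s_j||$ against $\gamma\wedge\gamma_\varepsilon^{n-1}$. Hence $\int f_\varepsilon\,\gamma\wedge\gamma_\varepsilon^{n-1}\to0$.

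The forms $\Theta_{j,\varepsilon}=\Theta_j+dd^c\log(|s_j|^2+\varepsilon^2)$ are bounded below by a fixed negative multiple of $f_\varepsilon\gamma$. So for some $C$ independent of $\varepsilon$ and $t$, the form
\[ R=\sum|a_j+t|\,\Theta_{j,\varepsilon}+C(f_\varepsilon+t)\gamma \]
is semipositive and dominates $-\Ric\gamma_\varepsilon$. By the Chern--Weil formula, every subsheaf $\sG\subset\Omega^1_Y$ satisfies $\cc_1(\sG)\cdot\gamma^{n-1}\le\int R\wedge\gamma_\varepsilon^{n-1}$. Letting $\varepsilon\to0$ and then $t\to0$ gives $\cc_1(\sG)\cdot\gamma^{n-1}\le\sum|a_j|\,E_j\cdot\gamma^{n-1}$. The right-hand side tends to zero as $[\gamma]\to\omega$.
\end{proof}

Thus \ref{d2} implies \ref{d1}. By Remark~\ref{compare} and Section~\ref{aux}, condition \ref{d1} implies $\delta(X,\omega)=0$, so Theorem~\ref{main} applies. The non-klt locus has dimension at most $n-3$, which is less than $(n-1)/2$ for $n\le4$. The last assertion now follows from Corollary~\ref{cor I}. \qed

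\subsection{Sharpness}

\begin{exam}[Joins of abelian varieties]\label{join}
Let $A_1$ and $A_2$ be abelian varieties of dimensions $d_1\ge d_2\ge1$, embedded by very ample line bundles $L_1$ and $L_2$. Let $X$ be the normalization of their join. It has dimension $n=d_1+d_2+1$. It is obtained from $\PP(L_1\oplus L_2)\to A_1\times A_2$ by contracting the two natural sections onto $A_1$ and $A_2$. The sum of these sections is anticanonical. So $K_X$ is trivial, and $X$ is log canonical with non-klt locus $X\sg=A_1\sqcup A_2$. The smooth locus is a principal $\C^*$-bundle over $A_1\times A_2$. Thus $X$ satisfies the conditions of Theorem~\ref{main}, but it is not a torus quotient.

For every $n\ge3$ we may take $d_1=\lceil(n-1)/2\rceil$, so the bound in \ref{c2} is optimal. For $n\ge5$ this gives $d_2\ge2$, and $X$ is smooth in codimension two. Then $\tc_2(X)=0$, as $\sT_{X\sm}$ is an extension of trivial bundles. So the bound $n\le4$ in Corollary~\ref{cor II} is optimal too.
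\end{exam}

\begin{exam}[A canonical cone]\label{cone}
Let $S$ be a smooth ample divisor in an abelian threefold. Then $K_S$ is ample and $\cc_2(S)=K_S^2$. Let $X$ be the projective cone over $(S,K_S)$. Its smooth locus is the total space of $K_S$. So $K_X$ is trivial, and
\[ \cc_2(X\sm)=\cc_2(S)-K_S^2=0\quad\text{in }H^4(X\sm,\R)=H^4(S,\R). \]
Hence $\cc_1(X)=0$ and $\tc_2(X)=0$. But the divisor over the vertex has discrepancy $-2$, so \ref{m3} fails.
\end{exam}

\begin{thebibliography}{GKKP11}

\bibitem[AG62]{AG62} A.~Andreotti and H.~Grauert, \emph{Th\'eor\`emes de finitude pour la cohomologie des espaces complexes}, Bull. Soc. Math. France \textbf{90} (1962).

\bibitem[Ati82]{Ati82} M.~F. Atiyah, \emph{Convexity and commuting Hamiltonians}, Bull. London Math. Soc. \textbf{14} (1982).

\bibitem[BFPT24]{BFPT24} F.~Bernasconi, S.~Filipazzi, Zs.~Patakfalvi and N.~Tsakanikas, \emph{A strong counterexample to the log canonical Beauville--Bogomolov decomposition}, with an appendix by N.~M\"uller, arXiv:2407.17260.

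\bibitem[Cam04]{Cam04} F.~Campana, \emph{Orbifolds, special varieties and classification theory}, Ann. Inst. Fourier \textbf{54} (2004).

\bibitem[CCE15]{CCE15} F.~Campana, B.~Claudon and P.~Eyssidieux, \emph{Repr\'esentations lin\'eaires des groupes k\"ahl\'eriens: factorisations et conjecture de Shafarevich lin\'eaire}, Compos. Math. \textbf{151} (2015).

\bibitem[Che22]{Che22} X.~Chen, \emph{Admissible Hermitian--Yang--Mills connections over normal varieties}, arXiv:2205.12305.

\bibitem[CGG22]{CGG22} B.~Claudon, P.~Graf and H.~Guenancia, \emph{Numerical characterization of complex torus quotients}, Comment. Math. Helv. \textbf{97} (2022).

\bibitem[CGG24]{CGG24} B.~Claudon, P.~Graf and H.~Guenancia, \emph{Equality in the Miyaoka--Yau inequality and uniformization of non-positively curved klt pairs}, C. R. Math. \textbf{362} (2024).

\bibitem[Del70]{Del70} P.~Deligne, \emph{\'Equations diff\'erentielles \`a points singuliers r\'eguliers}, Lecture Notes in Math. 163, Springer, 1970.

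\bibitem[Dem90]{Dem90} J.-P. Demailly, \emph{Cohomology of $q$-convex spaces in top degrees}, Math. Z. \textbf{204} (1990).

\bibitem[Den21]{Den21} Y.~Deng, \emph{A note on the Simpson correspondence for semistable Higgs bundles}, Pure Appl. Math. Q. \textbf{17} (2021).

\bibitem[Dru21]{Dru21} S.~Druel, \emph{Projectively flat log smooth pairs}, arXiv:2112.05449.

\bibitem[DLB22]{DLB22} S.~Druel and F.~Lo~Bianco, \emph{Numerical characterization of some toric fiber bundles}, Math. Z. \textbf{300} (2022).

\bibitem[EV86]{EV86} H.~Esnault and E.~Viehweg, \emph{Logarithmic de Rham complexes and vanishing theorems}, Invent. Math. \textbf{86} (1986).

\bibitem[EV92]{EV92} H.~Esnault and E.~Viehweg, \emph{Lectures on vanishing theorems}, Birkh\"auser, 1992.

\bibitem[Fau22]{Fau22} M.~Faulk, \emph{Hermitian--Einstein metrics on stable vector bundles over compact K\"ahler orbifolds}, arXiv preprint, 2022.

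\bibitem[Fle88]{Fle88} H.~Flenner, \emph{Extendability of differential forms on non-isolated singularities}, Invent. Math. \textbf{94} (1988).

\bibitem[FO25]{FO25} X.~Fu and W.~Ou, \emph{Orbifold Bogomolov--Gieseker inequalities on compact K\"ahler varieties}, arXiv:2511.03530.

\bibitem[Fuj78]{Fuj78} A.~Fujiki, \emph{On automorphism groups of compact K\"ahler manifolds}, Invent. Math. \textbf{44} (1978).

\bibitem[GK20]{GK20} P.~Graf and T.~Kirschner, \emph{Finite quotients of three-dimensional complex tori}, Ann. Inst. Fourier \textbf{70} (2020), arXiv:1701.04749.

\bibitem[GKK10]{GKK10} D.~Greb, S.~Kebekus and S.~J. Kov\'acs, \emph{Extension theorems for differential forms and Bogomolov--Sommese vanishing on log canonical varieties}, Compos. Math. \textbf{146} (2010).

\bibitem[GKKP11]{GKKP11} D.~Greb, S.~Kebekus, S.~J. Kov\'acs and T.~Peternell, \emph{Differential forms on log canonical spaces}, Publ. Math. IH\'ES \textbf{114} (2011).

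\bibitem[GKP16]{GKP16} D.~Greb, S.~Kebekus and T.~Peternell, \emph{\'Etale fundamental groups of Kawamata log terminal spaces, flat sheaves, and quotients of abelian varieties}, Duke Math. J. \textbf{165} (2016).

\bibitem[GKP21]{GKP21} D.~Greb, S.~Kebekus and T.~Peternell, \emph{Projectively flat klt varieties}, J. \'Ec. polytech. Math. \textbf{8} (2021).

\bibitem[Gue16]{Gue16} H.~Guenancia, \emph{Semistability of the tangent sheaf of singular varieties}, Algebr. Geom. \textbf{3} (2016).

\bibitem[GP26]{GP26} H.~Guenancia and M.~P\u aun, \emph{A complex analytic approach to orbifold Chern classes on singular varieties and its applications}, arXiv:2601.08627.

\bibitem[Iwa21]{Iwa21} M.~Iwai, \emph{On the structure of a log smooth pair in the equality case of the Bogomolov--Gieseker inequality}, arXiv:2103.08779.

\bibitem[IJZ25]{IJZ25} M.~Iwai, S.~Jinnouchi and S.~Zhang, \emph{The Miyaoka--Yau inequality for singular varieties with big canonical or anticanonical divisors}, arXiv:2507.08522.

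\bibitem[JR13]{JR13} P.~Jahnke and I.~Radloff, \emph{Semistability of restricted tangent bundles and a question of I.~Biswas}, Internat. J. Math. \textbf{24} (2013).

\bibitem[Kol07]{Kol07} J.~Koll\'ar, \emph{Lectures on resolution of singularities}, Princeton University Press, 2007.

\bibitem[KM98]{KM98} J.~Koll\'ar and S.~Mori, \emph{Birational geometry of algebraic varieties}, Cambridge University Press, 1998.

\bibitem[KO25]{KO25} J.~Koll\'ar and W.~Ou, \emph{Orbifold modifications of complex analytic spaces}, arXiv:2512.20708.

\bibitem[Ko\l98]{Kol98} S.~Ko\l odziej, \emph{The complex Monge--Amp\`ere equation}, Acta Math. \textbf{180} (1998).

\bibitem[Lan00]{Lan00} A.~Langer, \emph{Chern classes of reflexive sheaves on normal surfaces}, Math. Z. \textbf{235} (2000).

\bibitem[Lie78]{Lie78} D.~Lieberman, \emph{Compactness of the Chow scheme: applications to automorphisms and deformations of K\"ahler manifolds}, in Lecture Notes in Math. 670, Springer, 1978.

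\bibitem[LT18]{LT18} S.~Lu and B.~Taji, \emph{A characterization of finite quotients of abelian varieties}, Int. Math. Res. Not. (2018).

\bibitem[Nak88]{Nak88} H.~Nakajima, \emph{Compactness of the moduli space of Yang--Mills connections in higher dimensions}, J. Math. Soc. Japan \textbf{40} (1988).

\bibitem[Ou25]{Ou25} W.~Ou, \emph{Orbifold Chern classes and Bogomolov--Gieseker inequalities}, arXiv:2512.22273.

\bibitem[RRV71]{RRV71} J.-P. Ramis, G.~Ruget and J.-L. Verdier, \emph{Dualit\'e relative en g\'eom\'etrie analytique complexe}, Invent. Math. \textbf{13} (1971).

\bibitem[SBW94]{SBW94} N.~I. Shepherd-Barron and P.~M.~H. Wilson, \emph{Singular threefolds with numerically trivial first and second Chern classes}, J. Algebraic Geom. \textbf{3} (1994).

\bibitem[Sim92]{Sim92} C.~Simpson, \emph{Higgs bundles and local systems}, Publ. Math. IH\'ES \textbf{75} (1992).

\bibitem[Tak85]{Tak85} K.~Takegoshi, \emph{Relative vanishing theorems in analytic spaces}, Duke Math. J. \textbf{52} (1985).

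\bibitem[Uhl82]{Uhl82} K.~Uhlenbeck, \emph{Connections with $L^p$ bounds on curvature}, Comm. Math. Phys. \textbf{83} (1982).

\bibitem[Wah93]{Wah93} J.~Wahl, \emph{Second Chern class and Riemann--Roch for vector bundles on resolutions of surface singularities}, Math. Ann. \textbf{295} (1993).

\bibitem[Wan21]{Wan21} J.~Wang, \emph{On the Iitaka conjecture $C_{n,m}$ for K\"ahler fibre spaces}, Ann. Fac. Sci. Toulouse Math. \textbf{30} (2021), arXiv:1907.06705.

\bibitem[Win04]{Win04} J.~Winkelmann, \emph{On manifolds with trivial logarithmic tangent bundle}, Osaka J. Math. \textbf{41} (2004).

\bibitem[Wu23]{Wu23} X.~Wu, \emph{On compact K\"ahler orbifold}, arXiv:2302.11914.

\bibitem[Yau78]{Yau78} S.-T. Yau, \emph{On the Ricci curvature of a compact K\"ahler manifold and the complex Monge--Amp\`ere equation, I}, Comm. Pure Appl. Math. \textbf{31} (1978).

\end{thebibliography}

\end{document}
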